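\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BMO}{\mathrm{BMO}^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

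\title{Maximality of $\BMO$ and non-existence of a largest critical space
for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the Koch--Tataru space $\BMO$ is the largest translation and
scale invariant Banach space in which the Navier--Stokes equations on $\R^d$,
$d\geq2$, are well-posed for small data. We prove that it is maximal: on every
strictly larger space with these invariances, the solution map fails to be
continuous on any neighbourhood of zero. It also contains every such well-posed
space that is stable under smooth localisation. Nevertheless, it is not the
largest. We construct an invariant space, not contained in $\BMO$, in which
small data give global solutions with Lipschitz dependence. It follows that
there is no largest critical space. The negative results adapt a coupling used
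by Lyons and by Chevyrev to rule out Banach spaces that carry Gaussian fields.
\end{abstract}

\section{Introduction}

Let $d\geq 2$. This article concerns the incompressible Navier--Stokes equations
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t u=\Delta u-\PP\nabla\cdot(u\otimes u)&\text{on }(0,\infty)\times\R^d,\\
u(0,\cdot)=u_0,\quad \dv u_0=0,
\end{cases}
\end{equation}
where $\PP$ is the Leray projection. The equations are invariant under
translations and under the scaling $u_0\mapsto\lambda u_0(\lambda\,\cdot)$.
A Banach space of data is \emph{critical} if its norm has the same invariances
(see Definition~\ref{def:critical}). The classical examples, with $d<p<\infty$, are
\[
\dot H^{d/2-1}\subset L^d\subset\dot B^{-1+d/p}_{p,\infty}\subset\BMO
\subset\dot B^{-1}_{\infty,\infty}.
\]
Small data in the first four spaces give global solutions, by the work of
Fujita--Kato~\cite{FK}, Kato~\cite{Kato}, Cannone~\cite{Cannone},
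Planchon~\cite{Planchon} and Koch--Tataru~\cite{KT}. The last space contains
every critical space~\cite{Meyer}, and Bourgain--Pavlovi\'c~\cite{BP} showed
that it is ill-posed.

Since~\cite{KT}, $\BMO$ has been the largest critical space known to be
well-posed, and it is commonly regarded as optimal. To our knowledge it has
remained open whether this is so. The question has two readings. Can $\BMO$ be
enlarged? Does it contain every other well-posed critical space? We answer both.
In the following informal statement, a space is \emph{local} if it is preserved
by $f\mapsto\PP(\Sigma f)$ for every smooth, compactly supported matrix field
$\Sigma$.

\begin{theorem}\label{thm:informal}
Consider~\eqref{eq:NS} with small data.
\begin{enumerate}
\item It is ill-posed in every critical space that strictly contains $\BMO$.
\item It is ill-posed in every local critical space that is not contained in $\BMO$.
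\item It is globally well-posed in some critical space that contains $L^d$ and is
not contained in $\BMO$.
\end{enumerate}
\end{theorem}

Here ill-posedness means that the solution at a fixed positive time does not
depend continuously on the datum, whichever translation invariant Banach norm is
used to measure the solution. In (iii) the solution stays in the space and is a
Lipschitz function of the datum. Theorems~\ref{thm:ill} and~\ref{thm:well} are
the precise statements.

\begin{corollary}\label{cor:largest}
Among the critical spaces in which~\eqref{eq:NS} is well-posed for small data,
$\BMO$ is maximal, and it is the largest local one. There is no largest one.
\end{corollary}

The earlier evidence for the optimality of $\BMO$ is of two kinds. First, $\BMO$
is the largest critical space whose heat extensions are locally square integrable
up to $t=0$~\cite{KT,ADT}. This settles the question if one requires
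$u\otimes u$ to be locally integrable up to $t=0$. But only
$\PP\nabla\cdot(u\otimes u)$ enters the equation, and the space in (iii) shows
that well-posedness does not need this requirement.

Second, particular spaces are known to be ill-posed. Germain~\cite{Germain} showed
that the second iterate is unbounded on $\dot B^{-1}_{\infty,q}$ for $q>2$.
Yoneda~\cite{Yoneda} proved ill-posedness in these spaces and in a generalised
Besov space still closer to $\BMO$. Deng--Yao~\cite{DY} treated
$\dot F^{-1}_{\infty,q}$ for $q>2$, and Iwabuchi--Takada~\cite{IT} treated
Fourier--Herz spaces. Wang~\cite{Wang} proved norm inflation in
$\dot B^{-1}_{\infty,q}$ for $q\leq2$; these spaces lie inside $\BMO$, and the
difficulty there is that the flow does not preserve smallness of the norm. These
arguments use explicit data adapted to the norm at hand. Our negative results
assume nothing about the form of the norm. In exchange, they give discontinuity
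and not norm inflation.

On the positive side, the Fourier spaces of Le~Jan--Sznitman~\cite{LJS},
Giga--Inui--Mahalov--Saal~\cite{GIMS}, Lei--Lin~\cite{LL} and
Cannone--Wu~\cite{CW} all embed in $\BMO$. Chemin--Gallagher~\cite{CG} obtain
global solutions from data that are large in $\dot B^{-1}_{\infty,\infty}$, but
their smallness condition is non-linear and does not define a ball in a Banach
space. Our construction uses Fourier majorants as in~\cite{LJS,GIMS,LL}, with the
weight $e^{-\sqrt t|\xi|}$ of Lemari\'e-Rieusset~\cite{LR}. The new ingredient is
to repeat a single majorant at infinitely many scales whose logarithms have
distinct differences.

The proof of (i) and (ii) rests on an idea of Chevyrev~\cite{Chevyrev}, who built
on a construction of Lyons~\cite{Lyons}. For the equation
$\partial_tu=\Delta u+B(u,Du)+P(u)$ on the torus, Chevyrev adds to a Gaussian
field a coupled copy, obtained from a Hilbert-type transform and an exchange of
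components. The copy has the same law, so it is no larger in any norm, while the
spatial mean of the quadratic term becomes a divergent sum of squares. The
solution follows its first Picard iterate, and this rules out at once all Banach
spaces that carry the field.

That argument requires that $B$ is not a total derivative, and so it
excludes~\eqref{eq:NS}, which conserves the mean. We replace the mean by the
pairing with a test field $\phi$, and we couple an arbitrary deterministic field
$f$ with $\PP(\Sigma f)$, where $\Sigma=\nabla\phi+\nabla\phi^{\mathsf T}$. The
interaction is again a sum of squares. It controls the local energy of
$e^{t\Delta}f$, which is the quantity that defines $\BMO$. To pass from the first
iterate to the solution we work inside a small ball of a space that is known to
be well-posed, as Bejenaru--Tao~\cite{BT} did for a Schr\"odinger equation.

\section{Preliminaries and main results}

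\subsection{Heat extensions and the Koch--Tataru theorem}

We write $a\lesssim b$ if $a\leq Cb$ for a fixed constant $C$, $\|\cdot\|_q$ for
the norm of $L^q(\R^d)$, and $B_r=B(0,r)$. A vector field is \emph{regular} if it
is real, divergence-free and smooth, and it is bounded together with each of its
derivatives. For $u$ on $(0,\infty)\times\R^d$, set
\[
[u]=\sup_{x\in\R^d,\,r>0}\Big(r^{-d}\int_0^{r^2}\!\!\int_{B(x,r)}|u|^2\Big)^{1/2},
\qquad
\|u\|_\sharp=\sup_{t>0}\sqrt t\,\|u(t)\|_\infty,
\]
and $\|u\|_\cK=[u]+\|u\|_\sharp$. Observe that
$[u]\lesssim\|u\|_{L^2_tL^\infty_x}$. For $f\in\cS'$, set
\[
\|f\|_{\BMO}=[e^{t\Delta}f],\qquad \|f\|_*=\|e^{t\Delta}f\|_\sharp .
\]
The second quantity is the norm of $\dot B^{-1}_{\infty,\infty}$. When we regard a
function space as a space of data, we mean its real divergence-free part.

By a solution of~\eqref{eq:NS} we mean a solution of
$u=e^{t\Delta}u_0+\cB(u,u)$, where
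\[
\cB(u,v)(t)=-\int_0^te^{(t-s)\Delta}\PP\nabla\cdot(u\otimes v)(s)\dd s .
\]
The operator $e^{t\Delta}\PP\nabla\cdot$ is a convolution whose kernel is bounded
by $C(\sqrt t+|x|)^{-d-1}$. The Picard iterates are $u^0=0$ and
$u^{n+1}=e^{t\Delta}u_0+\cB(u^n,u^n)$.

\begin{theorem}[Koch--Tataru~\cite{KT}]\label{thm:KT}
One has $\|f\|_*+\|\PP f\|_{\BMO}\lesssim\|f\|_{\BMO}$. If $\|u\|_\cK$ and
$\|v\|_\cK$ are finite, then the space-time integral defining $\cB(u,v)$
converges absolutely and $\|\cB(u,v)\|_\cK\lesssim\|u\|_\cK\|v\|_\cK$.
\end{theorem}

Hence there is $\eps_0>0$ such that, for $\|u_0\|_{\BMO}\leq\eps_0$, the Picard
iterates converge in $\|\cdot\|_\cK$ to a solution $u$ which is a Lipschitz
function of $u_0$. We write $\Phi_t(u_0)=u(t)$. The bilinear estimate also gives
\begin{equation}\label{eq:expansion}
\big\|u-e^{t\Delta}u_0-\cB(e^{t\Delta}u_0,e^{t\Delta}u_0)\big\|_\cK
\lesssim\|u_0\|^3_{\BMO}.
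\end{equation}

\subsection{Assumptions on the space}

\begin{definition}\label{def:critical}
A \emph{critical space} is a Banach space $X$ of real divergence-free fields,
continuously embedded in $\cS'$, on which translations and the dilations
$f\mapsto\lambda f(\lambda\,\cdot)$ act isometrically, and on which
$\|e^{t\Delta}f\|_X\leq\|f\|_X$ for $t>0$. It is \emph{local} if, for every
$\Sigma\in C_c^\infty(\R^d,\R^{d\times d})$, there is $C_\Sigma$ such that
$\PP(\Sigma f)\in X$ and $\|\PP(\Sigma f)\|_X\leq C_\Sigma\|f\|_X$ for all regular
$f\in X$.
\end{definition}

The condition on the heat flow follows from translation invariance if
translations are strongly continuous on $X$, or if the unit ball of $X$ is closed
in $\cS'$. The functional $f\mapsto e^\Delta f(0)$ is bounded on $X$, so
translating and rescaling gives
\begin{equation}\label{eq:Meyer}
\|f\|_*\lesssim\|f\|_X .
\end{equation}
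The critical Lebesgue and Besov spaces are local. So is $\BMO$, by
Lemma~\ref{lem:local} below.

The next definition isolates a weak consequence of well-posedness.

\begin{definition}
A critical space $X$ is \emph{admissible} if there are $T>0$, a neighbourhood
$\mathcal U$ of $0$ in $X$, a Banach space $W\hookrightarrow\cS'$ with translation
invariant norm, and a continuous map $\mathcal U\to W$ that agrees with $\Phi_T$
on $\{u_0\in\mathcal U:\|u_0\|_{\BMO}\leq\eps_0\}$.
\end{definition}

For example, $\BMO$ is admissible with $W=L^\infty$.

\subsection{Coupled fields}

Fix a basis $S_1,\dots,S_J$ of the real symmetric trace-free $d\times d$ matrices.
For each $j$, fix a divergence-free $\phi_j\in C_c^\infty(B_3,\R^d)$ such that
\[
\Sigma_j:=\nabla\phi_j+\nabla\phi_j^{\mathsf T}=S_j\quad\text{on }B_2 .
\]
To construct $\phi_j$, let $v=S_jx/2$, take $\zeta\in C_c^\infty(B_3)$ equal to $1$
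on $B_2$, and let the $i$-th component of $\phi_j$ be
$d^{-1}\sum_l\partial_l(\zeta(v_ix_l-v_lx_i))$. This field is divergence-free by
antisymmetry, and it equals $v$ on $B_2$.

\begin{definition}
For a regular field $f$, the \emph{coupled fields} are
$\cR_jf=\PP(\Sigma_jf)$, $1\leq j\leq J$. For a compactly supported matrix field
$\Sigma$ and $\tau\in(0,1]$, we write
\[
Q^\tau_\Sigma(f,g)=\int_0^\tau\scal{\Sigma e^{t\Delta}f,e^{t\Delta}g}\dd t .
\]
\end{definition}

Each $\cR_jf$ belongs to all the Sobolev spaces $H^k$, and is therefore regular.

\subsection{Main results}

\begin{theorem}\label{thm:ill}
Let $X$ be a critical space that is not contained in $\BMO$. Let $T>0$ and
$\eta\in(0,\eps_0]$. There is a divergence-free $\phi\in C_c^\infty$ with the
following properties.
\begin{enumerate}
\item If $X$ contains $\BMO$, then there are $v$ and $(v_n)_{n\geq1}$, all of
$\BMO$ norm at most $\eta$, such that $\|v\|_X\leq\eta$, $\|v_n-v\|_X\to0$, and
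\[
\inf_n\,\sup_{x\in\R^d}\big|\scal{\Phi_T(v_n)-\Phi_T(v),\phi(\cdot-x)}\big|>0 .
\]
\item If $X$ is local, then there are regular $v_n\in X$, all of $\BMO$ norm at
most $\eta$, such that $\|v_n\|_X\to0$ and $\inf_n|\scal{\Phi_T(v_n),\phi}|>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:well}
Let $d<p<\infty$. There are a critical space $X\supset\dot B^{-1+d/p}_{p,\infty}$
with rotation invariant norm, a Banach space $\cF$ of fields on
$(0,\infty)\times\R^d$ satisfying
\[
\|u\|_\sharp+\sup_{t>0}\|u(t)\|_X\lesssim\|u\|_\cF ,
\]
and constants $\eps_1,C_1>0$ with the following properties.
\begin{enumerate}
\item If $\|u_0\|_X\leq\eps_1$, then~\eqref{eq:NS} has a unique solution with
$\|u\|_\cF\leq C_1\eps_1$. It is smooth for $t>0$, it converges to $u_0$ in $\cS'$
as $t\to0$, and the map $u_0\mapsto u\in\cF$ is Lipschitz. It is the Koch--Tataru
solution if $\|u_0\|_{\BMO}\leq\eps_0$, and the unique bounded solution if
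$u_0\in L^\infty$.
\item The unit ball of $X$ contains Schwartz fields of arbitrarily large $\BMO$
norm. Moreover, there is $f\in X$ with
$e^{t\Delta}f\notin L^2((0,1)\times[-\pi,\pi]^d)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:informal} and Corollary~\ref{cor:largest}]
If $W\hookrightarrow\cS'$ has a translation invariant norm, then
$\sup_x|\scal{w,\phi(\cdot-x)}|\lesssim\|w\|_W$. Thus Theorem~\ref{thm:ill} shows
that the spaces in parts (i) and (ii) of Theorem~\ref{thm:informal} are not
admissible. Part (iii) is Theorem~\ref{thm:well}. The first sentence of the
corollary follows from (i), (ii) and the locality of $\BMO$. A largest well-posed
critical space would contain both $\BMO$ and the space of Theorem~\ref{thm:well}.
It would then strictly contain $\BMO$, contrary to (i).
\end{proof}

\begin{remark}
We do not know whether one can always take $v=0$ in Theorem~\ref{thm:ill}(i).
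Remark~\ref{rem:uniform} gives a variant that involves only regular data and a
single test function.
\end{remark}

The rest of the article is arranged as follows. In Section~\ref{sec:nonres} we
show that the errors created by the coupling are controlled by $\|f\|_*$. In
Section~\ref{sec:res} we show that, up to such errors,
$\sum_jQ^\tau_{\Sigma_j}(f,\cR_jf)$ dominates the energy of $e^{t\Delta}f$ on the
unit ball. Section~\ref{sec:pert} compares the solution with its first Picard
iterate. Section~\ref{sec:proof} proves Theorem~\ref{thm:ill} by applying these
estimates to fields that have unit norm in $\BMO$ and small norm in $X$.
Section~\ref{sec:well} proves Theorem~\ref{thm:well} and can be read independently
of Sections~\ref{sec:nonres}--\ref{sec:proof}.

\section{Non-resonant terms}\label{sec:nonres}

In this section $\Sigma\in C_c^\infty(\R^d,\R^{d\times d})$. Constants may depend
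on $\Sigma$, but they do not change when $\Sigma$ is translated.

\begin{lemma}\label{lem:local}
Let $f$ be regular with $\delta=\|f\|_*<\infty$. Set $U(t)=e^{t\Delta}f$ and
$z(t)=e^{t\Delta}(\Sigma f)-\Sigma U(t)$. Then, for $0<t\leq1$ and
$1\leq q\leq\infty$,
\begin{gather}
\|\Sigma f\|_{H^{-2}}+\|\Sigma U(t)\|_{H^{-2}}+t^{1/4}\|\Sigma U(t)\|_{H^{-1}}
+t^{1/2}\|\Sigma U(t)\|_q\lesssim\delta,\label{eq:neg}\\
\|z(t)\|_q\lesssim\delta.\label{eq:comm}
\end{gather}
Furthermore,
\begin{equation}\label{eq:split}
e^{t\Delta}(\Sigma f)=\mathbf 1_{t\leq1}\Sigma U(t)+w(t),\qquad
\|w\|_{L^2_tL^\infty_x}\lesssim\delta .
\end{equation}
In particular, $\|\PP(\Sigma f)\|_{\BMO}\lesssim\|f\|_{\BMO}$.
\end{lemma}

\begin{proof}
The $L^q$ bound in~\eqref{eq:neg} holds because $|U(t)|\leq\delta t^{-1/2}$ and
$\Sigma$ has compact support. Integrating by parts twice against a function in
$H^2$, we find $\|\Sigma\Delta U(s)\|_{H^{-2}}\lesssim\delta s^{-1/2}$. The
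$H^{-2}$ bounds therefore follow from
\[
\Sigma U(t)=\Sigma U(1)-\int_t^1\Sigma\Delta U(s)\dd s,\qquad 0\leq t\leq1 .
\]
The $H^{-1}$ bound follows by interpolation between $H^{-2}$ and $L^2$.

Next, $z(0)=0$ and
\[
(\partial_t-\Delta)z=2\sum_i\partial_i\big((\partial_i\Sigma)U\big)-(\Delta\Sigma)U .
\]
By Duhamel's formula, for $t\leq1$,
\[
\|z(t)\|_q\lesssim\int_0^t\big((t-s)^{-1/2}+1\big)\,\delta s^{-1/2}\dd s
\lesssim\delta .
\]
This is~\eqref{eq:comm}. At $t=1$ we obtain
$\|e^\Delta(\Sigma f)\|_q\lesssim\delta$ for $q=1$ and $q=\infty$. Hence
$\|e^{t\Delta}(\Sigma f)\|_\infty\lesssim\delta t^{-d/2}$ for $t\geq1$. This is
square integrable on $(1,\infty)$ because $d\geq2$, and~\eqref{eq:split} follows.
Finally, \eqref{eq:split} gives $\|\Sigma f\|_{\BMO}\lesssim[U]+\delta$, and we
apply Theorem~\ref{thm:KT}.
\end{proof}

The next lemma lets us store the partners of infinitely many fields in one datum.

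\begin{lemma}\label{lem:sum}
Suppose that $\Sigma$ is supported in $B_3$. Let $x_n=10ne_1$ and
$\Sigma^{(n)}=\Sigma(\cdot-x_n)$. Let $f_n$ be regular, with
$\|f_n\|_{\BMO}\leq1$, and suppose that $\delta_n=\|f_n\|_*$ satisfies
$\sum_n\delta_n\leq1$. Set $g_n=\PP(\Sigma^{(n)}f_n)$. Then $g=\sum_ng_n$
converges in $H^{-2}$ and, uniformly in $n$ and $\tau\in(0,1]$,
\[
\|g\|_{\BMO}\lesssim1,\qquad
\big|Q^\tau_{\Sigma^{(n)}}(f_n,g-g_n)\big|\lesssim\delta_n .
\]
\end{lemma}

\begin{proof}
Convergence follows from~\eqref{eq:neg}. Write $U_n=e^{t\Delta}f_n$, and let $z_n$
and $w_n$ be as in Lemma~\ref{lem:local}. By~\eqref{eq:split}, the heat extension
of $\sum_{n\leq M}\Sigma^{(n)}f_n$ is
\[
\mathbf 1_{t\leq1}\sum_{n\leq M}\Sigma^{(n)}U_n+\sum_{n\leq M}w_n .
\]
The second sum is bounded in $L^2_tL^\infty_x$. The terms of the first sum have
disjoint supports. A ball of radius $r\leq1$ meets at most one of these supports.
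A ball of radius $r>1$ meets $O(r)$ of them, and each term has bounded norm in
$L^2((0,1)\times\R^d)$. Thus $[\,\cdot\,]$ of the first sum is bounded uniformly
in $M$. By Theorem~\ref{thm:KT}, the partial sums of $\sum_ng_n$ are bounded in
$\BMO$, and Fatou's lemma gives $\|g\|_{\BMO}\lesssim1$.

Now let $m\neq n$ and $t\leq1$. We have
$e^{t\Delta}g_m=\PP(\Sigma^{(m)}U_m)+\PP z_m$. The kernel of $\PP$ and each of its
derivatives are bounded on $\{|x|\geq1\}$. Since the balls $B(x_m,4)$ and
$B(x_n,3)$ are at distance at least $1$, it follows that
\[
\|\PP(\Sigma^{(m)}U_m)\|_{L^2(B(x_n,3))}\lesssim\|\Sigma^{(m)}U_m\|_{H^{-2}} .
\]
By~\eqref{eq:neg} and~\eqref{eq:comm}, we conclude that
$|\scal{\Sigma^{(n)}U_n,e^{t\Delta}g_m}|\lesssim\delta_n\delta_mt^{-1/2}$. It
remains to sum over $m\neq n$ and integrate in $t$.
\end{proof}

\section{Resonant terms}\label{sec:res}

We write $(\xi\wedge a)_{il}=\xi_ia_l-\xi_la_i$ and $\curl h=\nabla\wedge h$. The
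following algebraic fact says that no divergence-free wave is invisible to all
the coupled fields.

\begin{lemma}\label{lem:symbol}
For all $\xi\in\R^d$ and $a\in\mathbb C^d$,
\[
|\xi||a|\lesssim|\xi\cdot a|+\sum_{j=1}^J|\xi\wedge S_ja| .
\]
\end{lemma}

\begin{proof}
By homogeneity and compactness, it is enough to show that $a=0$ if $\xi\neq0$ and
the right-hand side vanishes. Taking real and imaginary parts, we may assume that
$a$ is real. For every symmetric trace-free $S$, the vector $Sa$ is parallel to
$\xi$, while $a$ is orthogonal to $\xi$. Hence $a\cdot Sa=0$. The choice
$S=a\otimes a-d^{-1}|a|^2\,\mathrm{Id}$ gives $(1-d^{-1})|a|^4=0$.
\end{proof}

\begin{proposition}\label{prop:res}
There are $c,C>0$ such that, for all $\tau\in(0,1]$ and all regular $f$ with
$\|f\|_*<\infty$,
\[
\sum_{j=1}^JQ^\tau_{\Sigma_j}(f,\cR_jf)\geq
c\int_0^\tau\!\!\int_{B_1}|e^{t\Delta}f|^2\dd x\dd t-C\|f\|_*^2 .
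\]
\end{proposition}

\begin{proof}
Let $U=e^{t\Delta}f$ and $\delta=\|f\|_*$. By~\eqref{eq:comm}, the field
$e^{t\Delta}\cR_jf$ differs from $\PP(\Sigma_jU)$ by $O(\delta)$ in $L^2$. Also
$\|\Sigma_jU\|_2\lesssim\delta t^{-1/2}$. Since $\PP$ is an orthogonal projection,
\begin{equation}\label{eq:squares}
Q^\tau_{\Sigma_j}(f,\cR_jf)=\int_0^\tau\|\PP(\Sigma_jU)\|_2^2\dd t+O(\delta^2).
\end{equation}

Take $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. Plancherel's theorem and
Lemma~\ref{lem:symbol} give
\[
\|\chi U\|_2\lesssim\|\chi U\|_{H^{-1}}+\|\dv(\chi U)\|_{H^{-1}}
+\sum_j\|\curl(\chi S_jU)\|_{H^{-1}} .
\]
We have $\dv(\chi U)=\nabla\chi\cdot U$. Moreover, $S_j=\Sigma_j$ on $B_2$ and
$\curl=\curl\PP$ on $L^2$, so
\[
\curl(\chi S_jU)=\chi\curl\PP(\Sigma_jU)+\nabla\chi\wedge S_jU .
\]
The first term on the right is bounded in $H^{-1}$ by a multiple of
$\|\PP(\Sigma_jU)\|_2$. By~\eqref{eq:neg}, each of $\chi U$, $\nabla\chi\cdot U$
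and $\nabla\chi\wedge S_jU$ is $O(\delta t^{-1/4})$ in $H^{-1}$. Therefore
\[
\|U(t)\|_{L^2(B_1)}^2\lesssim\sum_j\|\PP(\Sigma_jU(t))\|_2^2+\delta^2t^{-1/2}.
\]
Integrate over $(0,\tau)$ and use~\eqref{eq:squares}.
\end{proof}

\section{Perturbative bounds}\label{sec:pert}

Changing the sign of $f$ isolates its interaction with $g$, whatever the
self-interactions may be.

\begin{lemma}\label{lem:pert}
For every $L\geq1$ there is $C_L$ with the following property. Let $\phi$ be a
translate of some $\phi_j$, and let $\Sigma=\nabla\phi+\nabla\phi^{\mathsf T}$. Let
$f$ and $g$ be divergence-free, with $\BMO$ norms at most $L$. For $\tau\in(0,1]$
and $0<\eps\leq\eps_0/(2L)$, the quantity
\[
D=\scal{\Phi_\tau(\eps(g+f))-\Phi_\tau(\eps(g-f)),\phi}
\]
satisfies
\[
\big|D-2\eps^2Q^\tau_\Sigma(f,g)\big|\leq
C_L\big(\tau\eps^2+\tau^{-1/2}\eps^3+\tau^{-1/2}\eps\|f\|_*\big).
\]
\end{lemma}

\begin{proof}
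Let $U=e^{t\Delta}f$ and $V=e^{t\Delta}g$. By~\eqref{eq:expansion}, the difference
of the two solutions is
\[
2\eps U+2\eps^2\big(\cB(U,V)+\cB(V,U)\big)+R,\qquad\|R\|_\cK\lesssim\eps^3 .
\]
At time $\tau$, the pairings of the first and last terms with $\phi$ are
$O(\tau^{-1/2}\eps\|f\|_*)$ and $O(\tau^{-1/2}\eps^3)$. Since $\PP\phi=\phi$,
\[
\scal{\cB(U,V)(\tau)+\cB(V,U)(\tau),\phi}
=\int_0^\tau\scal{(e^{(\tau-t)\Delta}\Sigma)U(t),V(t)}\dd t .
\]
If $\phi=\phi_j(\cdot-x_0)$, then
$|e^{(\tau-t)\Delta}\Sigma-\Sigma|(x)\lesssim\tau(1+|x-x_0|)^{-d-1}$. Covering
$\R^d$ by unit balls gives
\[
\int_0^1\!\!\int_{\R^d}(1+|x-x_0|)^{-d-1}|U||V|\dd x\dd t\lesssim[U][V]\leq L^2 .
\]
So the pairing above equals $Q^\tau_\Sigma(f,g)+O(\tau)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ill}}\label{sec:proof}

By scaling, it is enough to prove the theorem for one value $T=\tau$, which we
choose below.

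\emph{Step 1: normalisation.} Take $f\in X$ with $\|f\|_{\BMO}=\infty$, and set
$h_n=(e^{\Delta/n}-e^{n\Delta})f$. Then $\|h_n\|_X\leq2\|f\|_X$, and $h_n$ is
regular by~\eqref{eq:Meyer}. Since
$\|\Delta e^{s\Delta}f\|_\infty\lesssim s^{-3/2}\|f\|_*$, we have
\[
\|e^{t\Delta}h_n\|_\infty\leq\int_{t+1/n}^{t+n}\|\Delta e^{s\Delta}f\|_\infty\dd s
\leq C_n(1+t)^{-3/2}.
\]
Thus $h_n\in\BMO$. On the other hand, $e^{t\Delta}h_n\to e^{t\Delta}f$ pointwise for
$t>0$, so $\|h_n\|_{\BMO}\to\infty$ by Fatou's lemma.

Divide $h_n$ by its $\BMO$ norm. Then translate and rescale, so that a ball on
which this norm is nearly attained becomes $B_1$. We obtain regular fields
$f_n\in X$ with
\begin{equation}\label{eq:normalised}
\|f_n\|_{\BMO}=1,\qquad\|f_n\|_X\to0,\qquad
\int_0^1\!\!\int_{B_1}|e^{t\Delta}f_n|^2\geq\frac12 .
\end{equation}
By~\eqref{eq:Meyer}, $\delta_n:=\|f_n\|_*\to0$.

\emph{Step 2: choice of parameters.} Let $L\geq1$ bound the $\BMO$ norms of all
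the $\cR_jf_n$, as well as that of the field $g$ in Lemma~\ref{lem:sum} for each
of $\Sigma=\Sigma_1,\dots,\Sigma_J$. Let $c_0=c/(4J)$, with $c$ from
Proposition~\ref{prop:res}. Fix $\tau\in(0,1]$ with $C_L\tau\leq c_0/4$.

The times $t\in(\tau,1)$ contribute $O(\delta_n^2\log(1/\tau))$ to the integral
in~\eqref{eq:normalised}. Hence Proposition~\ref{prop:res} gives
\[
\liminf_{n\to\infty}\sum_{j=1}^JQ^\tau_{\Sigma_j}(f_n,\cR_jf_n)\geq\frac c2 .
\]
After passing to a subsequence, we have $\sum_n\delta_n\leq1$, and there is a
single index $j$ such that
\begin{equation}\label{eq:lower}
Q^\tau_{\Sigma_j}(f_n,\cR_jf_n)\geq c_0\quad\text{for all }n .
\end{equation}
Set $\phi=\phi_j$. From now on $\eps>0$ satisfies $2L\eps\leq\eta$ and
$C_L\tau^{-1/2}\eps\leq c_0/4$. For such $\eps$, the first two error terms in
Lemma~\ref{lem:pert} add up to at most $c_0\eps^2/2$.

\emph{Step 3: proof of (ii).} Let $v_n^\pm=\eps(\cR_jf_n\pm f_n)$. These fields
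are regular and have $\BMO$ norm at most $\eta$. Since $X$ is local,
$\|v_n^\pm\|_X\to0$. Lemma~\ref{lem:pert} and~\eqref{eq:lower} give
\begin{equation}\label{eq:gap}
\scal{\Phi_\tau(v_n^+)-\Phi_\tau(v_n^-),\phi}\geq c_0\eps^2
\quad\text{for all large }n .
\end{equation}
For each such $n$, one of the two signs gives a field $v_n$ with
$|\scal{\Phi_\tau(v_n),\phi}|\geq c_0\eps^2/2$.

\emph{Step 4: proof of (i).} Apply Lemma~\ref{lem:sum} to $\Sigma=\Sigma_j$ and the
fields $\tilde f_n=f_n(\cdot-x_n)$. The resulting field $g$ lies in $\BMO$, hence
in $X$, and it does not depend on $\eps$. Decrease $\eps$ so that $v=\eps g$
satisfies $\|v\|_X\leq\eta$. The fields $\tilde v_n^\pm=\eps(g\pm\tilde f_n)$ have
$\BMO$ norm at most $\eta$ and converge to $v$ in $X$. By~\eqref{eq:lower} and
Lemma~\ref{lem:sum},
\[
Q^\tau_{\Sigma^{(n)}}(\tilde f_n,g)\geq c_0-O(\delta_n).
\]
Lemma~\ref{lem:pert} now gives, for all large $n$,
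\[
\scal{\Phi_\tau(\tilde v_n^+)-\Phi_\tau(\tilde v_n^-),\phi(\cdot-x_n)}\geq c_0\eps^2 .
\]
For each such $n$, one of the two signs gives a field $v_n$ with
$|\scal{\Phi_\tau(v_n)-\Phi_\tau(v),\phi(\cdot-x_n)}|\geq c_0\eps^2/2$. \qed

\begin{remark}\label{rem:uniform}
The estimate~\eqref{eq:gap} does not use locality. Suppose only that the
divergence-free fields $h\in\bigcap_kH^k$ belong to $X$ and satisfy
$\|h\|_X\lesssim\|h\|_{\BMO}$. Then $\|v_n^\pm\|_X\lesssim\eps$ and
$\|v_n^+-v_n^-\|_X\to0$. So, if $X\not\subset\BMO$, the map
$u_0\mapsto\scal{\Phi_\tau(u_0),\phi}$ is not uniformly continuous on the regular
data in any ball of $X$ centred at zero.
\end{remark}

\section{Well-posedness outside \texorpdfstring{$\BMO$}{BMO-1}}\label{sec:well}

\subsection{A space of repeated majorants}

Let $N_k=2^{2^k}$ for $k\geq0$. For $0\leq m\in L^1(\R^d)$ and $N>0$, set
\[
D_Nm=N^{-d}m(\cdot/N),\qquad\Lambda m=\sum_{k\geq0}D_{N_k}m .
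\]
The $N_k$ are distinct powers of $2$, so a change of variables gives
\begin{equation}\label{eq:lacunary}
\int|\xi|e^{-\sqrt t|\xi|}\Lambda m\dd\xi
=\int m(\xi)\sum_kN_k|\xi|e^{-\sqrt tN_k|\xi|}\dd\xi\lesssim t^{-1/2}\|m\|_1 .
\end{equation}
In the same way, $\int|\xi|(1+|\xi|)^{-2}\Lambda m\dd\xi\lesssim\|m\|_1$.

Let $Y$ be the space of real divergence-free $f\in\cS'$ whose Fourier transform
is a function satisfying
\[
|\hat f(\xi)|\leq|\xi|\Lambda m(\xi)\quad\text{almost everywhere}
\]
for some $0\leq m\in L^1$. Let $\|f\|_Y$ be the infimum of $\|m\|_1$ over such
$m$. The last integral bound shows that $Y$ embeds continuously in $\cS'$. It is
complete, because the majorants of an absolutely convergent series can be summed.
Translations and the heat flow do not increase $|\hat f|$, and $\Lambda$ commutes
with rotations and with every $D_\lambda$. Hence $Y$ is a critical space with
rotation invariant norm.

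Let $\cE$ be the space of real divergence-free fields $u$ such that $\hat u$ is
jointly measurable and, for some $0\leq m\in L^1$ and every $t>0$,
\[
|\hat u(t,\xi)|\leq|\xi|e^{-\sqrt t|\xi|}\Lambda m(\xi)
\quad\text{almost everywhere}.
\]
With the infimum of $\|m\|_1$ as norm, $\cE$ is a Banach space. By
\eqref{eq:lacunary} and the inequality $e^{-t|\xi|^2}\leq e^{1/4}e^{-\sqrt t|\xi|}$,
\begin{equation}\label{eq:linE}
\|u\|_\sharp+\sup_t\|u(t)\|_Y\lesssim\|u\|_\cE,\qquad
\|e^{t\Delta}f\|_\cE\lesssim\|f\|_Y .
\end{equation}

For non-negative functions $a$ and $b$, define
\[
(a\star b)(\xi)=\int\frac{|\eta|\,|\xi-\eta|}{(|\eta|+|\xi-\eta|)^2}\,
a(\eta)b(\xi-\eta)\dd\eta .
\]
The choice of the scales $N_k$ is made for the sake of the next lemma.

\begin{lemma}\label{lem:algebra}
For all $0\leq m,m'\in L^1$ there is $0\leq m''\in L^1$ such that
\[
\Lambda m\star\Lambda m'\leq\Lambda m'',\qquad\|m''\|_1\leq5\|m\|_1\|m'\|_1 .
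\]
\end{lemma}

\begin{proof}
The weight in $\star$ is homogeneous of degree zero, so
$D_Nm\star D_Nm'=D_N(m\star m')$. Therefore
\[
\Lambda m\star\Lambda m'=\Lambda(m\star m')+h,\qquad
h=\sum_{k\neq l}D_{N_k}m\star D_{N_l}m' .
\]
The weight is at most $1$, so $\|m\star m'\|_1\leq\|m\|_1\|m'\|_1$. With
$\omega(\rho)=\rho/(1+\rho)^2\leq\min(\rho,\rho^{-1})$, we have
\[
\|h\|_1=\iint m(\eta)m'(\zeta)\sum_{k\neq l}
\omega\Big(2^{2^k-2^l}\frac{|\eta|}{|\zeta|}\Big)\dd\eta\dd\zeta .
\]
The integers $2^k-2^l$ with $k\neq l$ are pairwise distinct. Indeed, the sign
determines which index is larger, and the largest power of $2$ dividing the
difference determines the smaller index. The inner sum is thus at most
$\sup_\rho\sum_{n\in\mathbb Z}\omega(2^n\rho)\leq4$. Since
$h\leq\Lambda(D_{1/N_0}h)$, we can take $m''=m\star m'+D_{1/N_0}h$.
\end{proof}

\begin{lemma}\label{lem:bilE}
For $u,v\in\cE$, the time integral defining $\cB(u,v)(t)$ converges absolutely in
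$L^\infty$, and $\|\cB(u,v)\|_\cE\lesssim\|u\|_\cE\|v\|_\cE$. Moreover,
$\cB(u,v)(t)\to0$ in $\cS'$ as $t\to0$.
\end{lemma}

\begin{proof}
We first claim that, for $0\leq r\leq R$ and $R>0$,
\begin{equation}\label{eq:time}
\int_0^te^{-(t-s)r^2-\sqrt sR}\dd s\leq8e^{1/2}R^{-2}e^{-\sqrt tr}.
\end{equation}
Indeed, $(\sqrt t-\sqrt s)r\leq\sqrt{t-s}\,r\leq\frac12+\frac12(t-s)r^2$, so the
integrand is at most
\[
e^{1/2-\sqrt tr}\,e^{-(t-s)r^2/2-\sqrt s(R-r)} .
\]
The integral of the second factor is bounded both by $2r^{-2}$ and by
$2(R-r)^{-2}$. One of $r$ and $R-r$ is at least $R/2$, which proves the claim.

Let $m$ and $m'$ be majorants for $u$ and $v$. Apply~\eqref{eq:time} with
$r=|\xi|$ and $R=|\eta|+|\xi-\eta|$, and then Lemma~\ref{lem:algebra}. This gives
\[
\int_0^t|\xi|e^{-(t-s)|\xi|^2}\big(|\hat u(s)|*|\hat v(s)|\big)(\xi)\dd s
\lesssim|\xi|e^{-\sqrt t|\xi|}(\Lambda m\star\Lambda m')(\xi)
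\leq|\xi|e^{-\sqrt t|\xi|}\Lambda m''(\xi).
\]
Up to a constant, the left-hand side dominates the Fourier transform of
$\cB(u,v)(t)$. This proves the bilinear estimate. Integrating in $\xi$ and
using~\eqref{eq:lacunary} proves absolute convergence.

Finally, $\int_0^\infty(|\hat u(s)|*|\hat v(s)|)(\xi)\dd s\leq2\Lambda m''(\xi)$,
which is finite almost everywhere. Hence the Fourier transform of $\cB(u,v)(t)$
tends to zero almost everywhere as $t\to0$. It is dominated by a multiple of
$|\xi|\Lambda m''$, so it tends to zero in $\cS'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:well}}

Let $\alpha=\frac12-\frac d{2p}\in(0,\frac12)$. Equip
$Z=\dot B^{-1+d/p}_{p,\infty}$ with the norm
$\|f\|_Z=\sup_tt^\alpha\|e^{t\Delta}f\|_p$, and let $\cE_p$ be the space of real
divergence-free fields with
\[
\|w\|_{\cE_p}=\|w\|_\sharp+\sup_{t>0}\big(t^\alpha\|w(t)\|_p+\|w(t)\|_Z\big)<\infty .
\]
Then $\|e^{t\Delta}f\|_{\cE_p}\lesssim\|f\|_Z$. We take
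\[
X=Y+Z,\qquad\cF=\cE+\cE_p,
\]
with the usual infimum norms. The space $X$ is critical with rotation invariant
norm, and the bound on $\|u\|_\sharp+\sup_t\|u(t)\|_X$ follows from~\eqref{eq:linE}.

\emph{Proof of (i).} Suppose that $\|u\|_\sharp\leq1$ and $\|w\|_{\cE_p}\leq1$, so
that $\|u\otimes w(s)\|_p\lesssim s^{-1/2-\alpha}$. As in Kato's
method~\cite{Kato}, the kernel bound for $e^{t\Delta}\PP\nabla\cdot$ gives, for
$\sigma\geq0$,
\begin{align*}
\|e^{\sigma\Delta}\cB(u,w)(t)\|_p
&\lesssim\int_0^t(t+\sigma-s)^{-1/2}s^{-1/2-\alpha}\dd s\lesssim(t+\sigma)^{-\alpha},\\
\|\cB(u,w)(t)\|_\infty
&\lesssim\int_0^t(t-s)^{-\frac12-\frac d{2p}}s^{-1/2-\alpha}\dd s\lesssim t^{-1/2}.
\end{align*}
Also $|\scal{\cB(u,w)(t),\varphi}|\lesssim t^{1/2-\alpha}\|\nabla\PP\varphi\|_{p'}$
for $\varphi\in\cS$, and this tends to zero as $t\to0$. The same bounds hold for
$\cB(w,u)$. Together with Lemma~\ref{lem:bilE} and~\eqref{eq:linE}, they show that
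\[
\|e^{t\Delta}f\|_\cF\lesssim\|f\|_X,\qquad
\|\cB(u,v)\|_\cF\lesssim\|u\|_\cF\|v\|_\cF ,
\]
and that $\cB(u,v)(t)\to0$ in $\cS'$ as $t\to0$ for all $u,v\in\cF$.

The contraction mapping theorem now gives existence, uniqueness in a ball, and
Lipschitz dependence. The solution is the limit in $\cF$ of the Picard iterates,
and it attains its datum in $\cS'$. Restarted from any positive time it is a
bounded mild solution, and is therefore smooth.

If $\|u_0\|_{\BMO}\leq\eps_0$, the same iterates converge in $\|\cdot\|_\cK$. Both
norms dominate $\|\cdot\|_\sharp$, so the limits agree. If $u_0\in L^\infty$, the
iterates converge uniformly on a short time interval. Since $\|u\|_\sharp<\infty$,
our solution is then bounded for all time, and bounded mild solutions are unique.

\emph{Proof of (ii).} Take a real $\theta\in\cS$ with $\theta(0)=1$. For
$\rho\in(0,1]$ and $K\geq1$, define
\[
\psi_\rho(x)=\theta(\rho x)\sin x_1,\qquad
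\varphi_\rho=(-\partial_2\psi_\rho,\partial_1\psi_\rho,0,\dots,0),\qquad
f_{K,\rho}=\sum_{k<K}N_k\varphi_\rho(N_k\,\cdot).
\]
The field $f_{K,\rho}$ is Schwartz and divergence-free. Since
$|\hat\varphi_\rho|\leq|\xi||\hat\psi_\rho|$, we have
$|\hat f_{K,\rho}|\leq|\xi|\Lambda|\hat\psi_\rho|$. Hence, for all $K$ and $\rho$,
\[
\|f_{K,\rho}\|_X\leq\|\hat\psi_\rho\|_1\leq\|\hat\theta\|_1 .
\]
As $\rho\to0$ with $K$ fixed, $e^{t\Delta}f_{K,\rho}$ converges boundedly and
pointwise to $\sum_{k<K}N_ke^{-tN_k^2}\cos(N_kx_1)e_2$. The $N_k$ are distinct
positive integers, so orthogonality gives
\[
\lim_{\rho\to0}\int_0^1\!\!\int_{[-\pi,\pi]^d}|e^{t\Delta}f_{K,\rho}|^2\dd x\dd t
=\frac{(2\pi)^d}4\sum_{k<K}\big(1-e^{-2N_k^2}\big)\gtrsim K .
\]
This proves the first claim in (ii). If $e^{t\Delta}f$ belonged to
$L^2((0,1)\times[-\pi,\pi]^d)$ for every $f\in X$, the closed graph theorem would
make the map $f\mapsto e^{t\Delta}f$ bounded from $X$ to this space. That
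contradicts the last two displays. \qed

\begin{remark}
The fields $f_{K,\rho}$ show how the two theorems fit together. Their
time-integrated Reynolds stress is of size $K$, but it is almost constant in
space and so exerts almost no force. Coupling with $\PP(\Sigma f_{K,\rho})$ makes
the stress vary on the unit scale. The space $X$ remains well-posed because it
assigns a large norm to these coupled fields. By Theorem~\ref{thm:ill}(ii), it
cannot be local.
\end{remark}

\end{document}
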